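\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newcommand{\R}{\mathbb R}
\newcommand{\conv}{\operatorname{conv}}
\newcommand{\supp}{\operatorname{supp}}
\newenvironment{stat}[1]{\par\medskip\noindent{\bf #1}\itshape\ }{\par\medskip}
\newenvironment{pf}{\par\noindent{\it Proof.}\ }{\hfill$\Box$\par\medskip}

\begin{document}

\title{Uniqueness in the inverse back-scattering problem for sound-hard obstacles in three dimensions. Generic obstacles and obstacles of large volume}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A plane wave is sent to an unknown sound-hard obstacle in $\R^3$ and the echo is observed only in the direction from which the wave came. These {\it back-scattering data} are known to determine the convex hull of the obstacle. We show that they determine the obstacle itself, among {\it all} smooth obstacles, in two cases. One is that of a {\it generic} obstacle, in the sense of Baire category in the $C^\infty$ topology. The other is that of an arbitrary obstacle which fills at least $2/9$ of some ball containing it. No convexity, connectedness, analyticity or non-trapping condition is imposed. The question remains open for the meagre set of obstacles covered by neither result.

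\noindent AMS: 35R30, 35P25
\end{abstract}

\section{Introduction}

In sonar and in pulse-echo testing the emitter and the receiver are at the same place. Majda \cite{M} and Lax--Phillips \cite{LP3} showed that such observations determine the {\it convex hull} of an obstacle. Whether they also determine its concave and hidden parts is a long-standing question. The recent uniqueness theorems of Li--Liu--Shi \cite{LLS} and Li--Liu \cite{LL} assume convexity, and \cite{LL} describes the general problem as largely open.

This paper treats sound-hard obstacles in three dimensions and has two purposes. First we show that the answer is affirmative for generic obstacles. Second we give an explicit condition, involving only the volume, under which it is always affirmative. In both results the hypothesis concerns only one of the two obstacles being compared.

\subsection{Generic obstacles}

By an {\it obstacle} we mean the closure $K$ of a nonempty bounded open subset of $\R^3$ with $C^\infty$ boundary such that $\Omega_K=\R^3\setminus K$ is connected. We denote by $\nu$ the outward normal to $K$ and by $B_R$ the open ball of radius $R$ centered at $0$. For $k>0$ and $d\in S^2$ let $u$ be the solution of
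\[
(\Delta+k^2)u=0\ \text{ in }\Omega_K,\qquad \partial_\nu u=0\ \text{ on }\partial K
\]
for which $u-e^{ikd\cdot x}$ is outgoing. The scattering amplitude $A_K$ is defined by
\[
u(r\theta)=e^{ikr\,d\cdot\theta}+\frac{e^{ikr}}{r}\bigl(A_K(k,\theta,d)+o(1)\bigr),\qquad r\to\infty .
\]

\medskip
\noindent{\bf Inverse Problem.} Determine $K$ from $A_K(k,\theta,-\theta)$ given for all $(k,\theta)$ in a nonempty open subset of $(0,\infty)\times S^2$.
\medskip

We call $K$ {\it identifiable} if no other obstacle has the same data as $K$ on any such subset.

Let $\mathcal K$ be the set of all obstacles with the $C^\infty$ topology. A basic neighbourhood of $K$ consists of the sets $(\mathrm{id}+V)(K)$ with $V\in C_0^\infty(\R^3;\R^3)$ small in some $C^m$ norm. Normal graphs identify a neighbourhood of $K$ with an open subset of the Fr\'echet space $C^\infty(\partial K)$, so $\mathcal K$ is a Baire space.

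\begin{stat}{Theorem 1.1.}
The set of identifiable obstacles contains a countable intersection of open dense subsets of $\mathcal K$.
\end{stat}

High frequency methods rest on the sojourn times of reflected rays. An example of Livshits shows that these times need not determine an obstacle, even when all pairs of directions are used; see Petkov--Stoyanov \cite{PS}. In the proof of Theorem 1.1 high frequencies serve only to find the convex hull.

Other earlier results concern special shapes: Kress--Rundell \cite{KR} treat obstacles near a disc, and Christiansen \cite{C} treats strictly convex analytic obstacles. For {\it potentials}, Stefanov \cite{S} proved generic uniqueness from back-scattering data. We know of no earlier generic result for non-convex obstacles.

\subsection{Obstacles of large volume}

Theorem 1.1 does not tell us whether a given obstacle is identifiable. The second result does this for a large class. We write $|\cdot|$ for the volume.

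\begin{stat}{Theorem 1.2.}
Let $K$ be an obstacle contained in a closed ball $B$. If
\[
|K|\ge\frac29\,|B|, \tag{1.1}
\]
then $K$ is identifiable.
\end{stat}

\noindent{\bf Remark 1.1.} Condition (1.1) holds for a solid torus with radii $2$ and $1$, and for two unit balls separated by a gap of at most $0.15$. It also holds for a ball from which an arbitrary system of tunnels and chambers, connected to the outside, has been removed, provided at most $7/9$ of the volume is lost.
\medskip

The proof uses the purely imaginary scattering poles, whose study by a monotonicity argument is due to Lax--Phillips \cite{LP2}. Labreuche \cite{La} showed that one pole together with the far field of one resonant state determines a sound-soft obstacle. Zworski \cite{Z} showed that the singular part of the full scattering matrix at a pole determines the obstacle. Back-scattering data give only the {\it diagonal} of that singular part, so multiplicities are an obstruction; Liu \cite{Li} meets the same obstruction in an interior problem. We prove that (1.1) produces a pole at which every competing obstacle has only one resonant state.

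\subsection{Organization of the paper}

Theorem 1.1 is proved in Section 2. Subsections 2.1 and 2.2 contain two lemmas which are used for both theorems. In Subsection 2.3 we show that two obstacles with the same data share a convex cap. Subsection 2.4 gives a test for their equality in terms of point sources on this cap. The main step is in Subsections 2.5 and 2.6: a small corrugation of the cap, illuminated by plane waves with complex directions, radiates like any prescribed finite list of these sources. The proof is completed in Subsection 2.7.

Theorem 1.2 is proved in Section 3. Section 4 contains remarks and open problems.

\section{Proof of Theorem 1.1}

\subsection{The modified Helmholtz equation and the convex hull}

We use the following standard facts (see \cite{LP1,CK}).

\medskip
(S1) $A_K$ extends to a meromorphic function of $k\in\mathbb C$ with values in $C(S^2\times S^2)$. If $\operatorname{Im}k\ge0$ and $k\ne0$, then $k$ is not a pole and $A_K(k,\cdot,\cdot)$ is real analytic. For $k=i\tau$, $\tau>0$, it is the amplitude of the exponentially decaying scattered wave.

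(S2) For $k>0$ we have $A_K(k,\theta,d)=A_K(k,-d,-\theta)=\overline{A_K(-k,\theta,d)}$. The operator $I+\frac{ik}{2\pi}A_K(k)$ is unitary on $L^2(S^2)$, where $A_K(k)$ is the integral operator with kernel $A_K(k,\theta,d)$.
\medskip

Let $\tau>0$ and introduce the bilinear form
\[
E_D(u,\varphi)=\int_D(\nabla u\cdot\nabla\varphi+\tau^2u\varphi)\,dx .
\]
Let $v$ solve $(\Delta-\tau^2)v=0$ in $\R^3$. Define $w_K[v]\in H^1(\Omega_K)$ by
\[
E_{\Omega_K}(w_K[v],\varphi)=\int_{\partial K}\partial_\nu v\,\varphi\,dS\quad\text{for all }\varphi\in H^1(\Omega_K). \tag{2.1}
\]
The total field $u_K[v]=v+w_K[v]$ satisfies the Neumann condition. By Green's formula and (2.1),
\[
b_K(v,v'):=\int_{\partial K}\partial_\nu v\;u_K[v']\,dS=E_K(v,v')+E_{\Omega_K}(w_K[v],w_K[v']). \tag{2.2}
\]
This energy identity, and its use for large $\tau$ in the next lemma, come from Ikehata's enclosure method; compare \cite[Proposition 2.1]{I}. The definitions make sense also when $\partial K$ is only $C^2$. We then speak of a $C^2$ obstacle.

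Put $e_\zeta(x)=e^{\zeta\cdot x}$. The representation of $w_K[v]$ as the double layer potential of $u_K[v]$ gives
\[
4\pi A_K(i\tau,\theta,-\omega)=b_K(e_{\tau\theta},e_{\tau\omega}),\qquad\theta,\omega\in S^2. \tag{2.3}
\]

\begin{stat}{Lemma 2.1.}
Suppose that $K$ and $K'$ have the same data. Then $A_K(k,\theta,-\theta)=A_{K'}(k,\theta,-\theta)$ for all $\theta\in S^2$, as meromorphic functions of $k$. Moreover, with $\tau=1$,
\[
\conv K=\conv K',\qquad b_K(e_\zeta,e_\zeta)=b_{K'}(e_\zeta,e_\zeta)\quad(\zeta\in\mathbb C^3,\ \zeta\cdot\zeta=1). \tag{2.4}
\]
\end{stat}

\begin{pf}
The first assertion follows from (S1). Let $s_K(\theta)=\max_{x\in K}\theta\cdot x$. For $\tau\ge1$, (2.1), (2.2) and the trace theorem yield
\[
2\tau^2\int_Ke^{2\tau\theta\cdot x}dx\le b_K(e_{\tau\theta},e_{\tau\theta})\le C\tau^2e^{2\tau s_K(\theta)} .
\]
Hence $(2\tau)^{-1}\log b_K(e_{\tau\theta},e_{\tau\theta})\to s_K(\theta)$ as $\tau\to\infty$, and the convex hulls coincide.

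Every $\zeta$ with $\zeta\cdot\zeta=1$ can be written as $\theta_1\cos s+\theta_2\sin s$ with real orthonormal $\theta_1,\theta_2$ and $s\in\mathbb C$. Both sides of the second equality in (2.4) are entire in $s$, and they agree for real $s$.
\end{pf}

\subsection{A uniqueness lemma}

The following is Schiffer's argument (see \cite{LP1}). A cut-off takes care of the irregular set where the two boundaries meet.

\begin{stat}{Lemma 2.2.}
Let $K_1,K_2$ be $C^2$ obstacles and $\Omega_\infty$ the unbounded component of $\R^3\setminus(K_1\cup K_2)$. Let $\Pi$ be an open set, possibly empty, with $\Pi\setminus K_1=\Pi\setminus K_2\subset\Omega_\infty$. For $j=1,2$ let $u_j\in C^1(\overline{\Omega_{K_j}})$, $u_j\not\equiv0$, satisfy $(\Delta-\tau^2)u_j=0$ in $\Omega_{K_j}$ and $\partial_\nu u_j=0$ on $\partial K_j\setminus\Pi$. If $u_1=u_2$ in $\Omega_\infty$, then $K_1=K_2$.
\end{stat}

\begin{pf}
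The open set $D=\Omega_{K_1}\setminus\overline{\Omega_\infty}$ is bounded, and $\overline D\cap\Pi=\emptyset$. Let $x\in\partial D\cap\Omega_{K_1}$. Then $x\in\partial\Omega_\infty$, and hence $x\in\partial K_2$. Choose a neighbourhood $O\subset\Omega_{K_1}$ of $x$ such that $O\setminus K_2$ is connected. This set meets $\Omega_\infty$, so it is contained in $\Omega_\infty$. Thus in $O$ the set $D$ coincides with the interior of $K_2$, and $\partial_\nu u_1=\partial_\nu u_2=0$ on $\partial D\cap O$.

Let $\varrho=\operatorname{dist}(\cdot,K_1)$ and $\chi_\varepsilon=\chi(\varrho/\varepsilon)$, where $\chi$ is smooth, $\chi=0$ on $(-\infty,1]$ and $\chi=1$ on $[2,\infty)$. Green's formula gives
\[
\int_D\chi_\varepsilon(|\nabla u_1|^2+\tau^2|u_1|^2)\,dx=-\frac1\varepsilon\int_D\chi'(\varrho/\varepsilon)\,\overline{u_1}\,\nabla u_1\cdot\nabla\varrho\,dx .
\]
The last integrand is supported in a set of volume $O(\varepsilon)$. The function $\nabla u_1\cdot\nabla\varrho$ is continuous up to $\partial K_1$ and vanishes on $\overline D\cap\partial K_1$. So the right-hand side tends to $0$ with $\varepsilon$, and $u_1=0$ in $D$.

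Since $u_1$ is analytic and nonzero on the connected set $\Omega_{K_1}$, the set $D$ is empty. Therefore $\Omega_{K_1}$ does not meet the interior of $K_2$, that is, $K_2\subset K_1$. The opposite inclusion follows by symmetry.
\end{pf}

\subsection{Reduction to a common cap}

In the rest of Section 2 we take $\tau=1$. For $C^2$ obstacles we write $L_j\to L$ if $L_j=\Theta_j(L)$ with diffeomorphisms $\Theta_j$ of $\R^3$ such that $\|\Theta_j-\mathrm{id}\|_{C^1}\to0$. After pulling (2.1) back by $\Theta_j$, the forms and the right-hand sides converge in norm. Hence $b_{L_j}(v,v)\to b_L(v,v)$.

By approximating defining functions with polynomials having rational coefficients, we obtain a countable dense subset of $\mathcal K$ which consists of obstacles with real analytic boundary. For $K^0$ in this subset and $n\in\mathbb N$ let
\[
\mathcal C=\{(\mathrm{id}+V)(K^0):\ \supp V\subset\overline{B_n},\ \|V\|_{C^{2,1}}\le n,\ |DV|\le1/2\}.
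\]
These countably many classes cover $\mathcal K$. Each of them is uniformly bounded and has the following two properties, the first by the Arzel\`a--Ascoli theorem.

\medskip
(C1) Every sequence in $\mathcal C$ has a subsequence converging to a member of $\mathcal C$.

(C2) There is $r_{\mathcal C}>0$ such that every $L\in\mathcal C$ contains the inner tangent ball of radius $r_{\mathcal C}$ at each of its boundary points.
\medskip

Fix $\mathcal C$ and a rational $\sigma>0$. Let $\mathcal B$ be the set of $K\in\mathcal K$ for which some $K'\in\mathcal C$ satisfies (2.4) and $d_H(K,K')\ge\sigma$, where $d_H$ is the Hausdorff distance. By (C1), $\mathcal B$ is closed. By Lemma 2.1, every obstacle which is not identifiable lies in one of these countably many sets. So Theorem 1.1 is a consequence of the next statement.

\begin{stat}{Proposition 2.1.}
The set $\mathcal B$ has no interior point.
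\end{stat}

Suppose the contrary, and fix an interior point $K$ of $\mathcal B$ with {\it real analytic} boundary. Conditions (2.4), (C1) and (C2) are invariant under a common rigid motion. Considering a point where $K$ touches a circumscribed sphere, we may therefore assume that
\[
0\in K\subset\{x_3\le-c|x|^2\},\qquad c>0 .
\]
Write $x=(y,x_3)$ with $y\in\R^2$. In some ball $B_{r_0}$ the obstacle is given by $x_3\le\gamma(y)$. Here $\gamma$ is analytic with negative definite Hessian for $|y|\le r_0$, and $\gamma(0)=0$, $\nabla\gamma(0)=0$.

We call a real function $h\in C_0^\infty(\R^2)$ {\it small} if its $C^2$ norm is sufficiently small and its support is sufficiently close to $0$. Let $K^h$ be the obstacle obtained by replacing $\gamma$ with $\gamma+h$. Put $\Pi_\delta=\{x_3>-\delta\}$.

\begin{stat}{Lemma 2.3.}
For all sufficiently small $\delta>0$ the following holds. If $h$ is small, $K'\in\mathcal C$ and $\conv K'=\conv K^h$, then $K'\cap\Pi_\delta=K^h\cap\Pi_\delta$.
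\end{stat}

\begin{pf}
Let $z\in\partial K^h\cap\Pi_{3\delta}$. The function $\gamma+h$ is strictly concave, and $K^h\setminus B_{r_0}\subset\{x_3\le-cr_0^2\}$. If $\delta$ and $h$ are small, the tangent plane at $z$ is close to $\{x_3=0\}$. It therefore supports $K^h$ and meets it only at $z$. Thus $z$ is an extreme point of $C=\conv K^h=\conv K'$. Consequently $z\in\partial K'$, and both obstacles have the same normal at $z$.

The connected set $\operatorname{int}C\cap\Pi_{3\delta}$ meets $K^h$ but not $\partial K^h$, so it lies in $K^h$. This gives $K'\cap\Pi_\delta\subset K^h$. Conversely let $x\in K^h\cap\Pi_\delta$, and let $z$ be a nearest point of $\partial K^h$. Then $x=z-s\nu(z)$ with $0\le s<2\delta$, so $z\in\Pi_{3\delta}$. If $\delta<r_{\mathcal C}$, then (C2) gives $x\in K'$.
\end{pf}

Fix such a $\delta<cr_0^2$ and write $\Pi=\Pi_\delta$. The set $\Pi\setminus K$ is connected. Choose $R$ such that $B_R$ contains $K$ and all members of $\mathcal C$, and put
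\[
\mathcal A=\{L:\ L\text{ is a }C^2\text{ obstacle},\ L\subset\overline{B_R},\ L\cap\Pi=K\cap\Pi\}.
\]
For $L\in\mathcal A$ we define $L^h$ in the same way as $K^h$. Lemma 2.3 says that $K'=L^h$ for some $L\in\mathcal A$.

Finally fix $r>0$ with $2r<\min(r_0,\delta/4)$. Let $\Gamma\subset B_{r/2}$ be the graph of $\gamma$ over a small open disc centered at $0$. We use $y$ as a coordinate on $\Gamma$ and denote the surface gradient by $\nabla_\Gamma$.

\subsection{Sources on the cap}

Set
\[
Q=\overline{B_R}\setminus\Pi,\qquad U=\{|x|<R+2,\ x_3<-\delta/3\}\setminus Q,\qquad Y=U\setminus K .
\]
Note that $U\setminus L^h=Y$ for all $L\in\mathcal A$ and small $h$. Choose a smooth real $\eta$ which vanishes near $Q$ and equals $1$ wherever $x_3\ge-\delta/2$ or $|x|\ge R+1$. Then $\nabla\eta$ has compact support in $U$.

Let $\mathcal V$ be the space of $u\in L^2(Y)$ such that $\varphi u\in H^1(\Omega_K)$ and $E_Y(u,\varphi)=0$ for all $\varphi\in C_0^\infty(U)$. Caccioppoli's inequality gives $\|\varphi u\|_{H^1}\le C_\varphi\|u\|_{L^2(Y)}$ on $\mathcal V$. Hence $\mathcal V$ is closed in $L^2(Y)$, and
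\[
[u,u']=\int_Y(u'\nabla u-u\nabla u')\cdot\nabla\eta\,dx
\]
is a bounded bilinear form on $\mathcal V$. By Rellich's compactness theorem,
\[
u_j\rightharpoonup u,\ \ u_j'\rightharpoonup u'\ \text{ in }\mathcal V\quad\Longrightarrow\quad[u_j,u_j']\to[u,u']. \tag{2.5}
\]

For $L\in\mathcal A$ and small $h$ we have
\[
\bigl[u_{K^h}[v],u_{L^h}[v]\bigr]=b_{L^h}(v,v)-b_{K^h}(v,v). \tag{2.6}
\]
Indeed, denote the two fields by $u=v+w$ and $u'=v+w'$. Testing their equations in $B_{R+2}$ with $\eta u'$ and $\eta u$, we get $[u,u']=\int_{\partial B_{R+2}}(u'\partial_\nu u-u\partial_\nu u')\,dS$. The pair $w,w'$ contributes zero, since both decay. By Green's formula the pairs $w',v$ and $v,w$ contribute $b_{L^h}(v,v)$ and $-b_{K^h}(v,v)$.

For $L\in\mathcal A$ and $f\in L^2(Y)$ define $q_{L,f}\in H^1(\Omega_L)$ by $E_{\Omega_L}(q_{L,f},\varphi)=\int_Yf\varphi\,dx$ for all $\varphi\in H^1(\Omega_L)$. Its $H^1$ norm is at most $\|f\|_{L^2}$, and it solves the homogeneous Neumann problem in $B_{2r}\setminus K$. Local elliptic estimates give, with constants independent of $L$,
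\[
\|q_{L,f}\|_{C^m(\overline{B_r\setminus K})}\le C_m\|f\|_{L^2},\qquad m=0,1,\dots \tag{2.7}
\]
Solutions of an elliptic boundary problem with analytic coefficients, boundary and data are analytic up to the boundary \cite[Chapter 6]{Mo}. Thus $q_{L,f}$ is analytic on $\Gamma$.

For a compactly supported distribution $T$ on $\Gamma$, estimate (2.7) allows us to define $P_LT\in L^2(Y)$ by
\[
\int_Yf\,P_LT\,dx=\langle T,q_{L,f}\rangle,\qquad f\in L^2(Y).
\]
We identify $g\in C_0^\infty(\Gamma)$ with $g\,dS$. Then $P_Lg$ is the restriction to $Y$ of the solution $G_Lg\in H^1(\Omega_L)$ of $E_{\Omega_L}(G_Lg,\varphi)=\int_\Gamma g\varphi\,dS$. Mollifying $T$, we see that $P_LT\in\mathcal V$ for every $T$.

Let $L_j\in\mathcal A$ and $L_j\to L$. Then $L\in\mathcal A$, and pulling back shows that $q_{L_j,f}\to q_{L,f}$ in $L^2_{\rm loc}(\Omega_L)$. By (2.7) the convergence also holds in $C^\infty(\Gamma)$. Therefore
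\[
P_{L_j}T\rightharpoonup P_LT\quad\text{in }\mathcal V. \tag{2.8}
\]

Now define $H_L(T,T')=[P_KT,P_LT']$. Testing the equations of $G_Kg$ and $G_Lg'$ with $\eta G_Lg'$ and $\eta G_Kg$, we obtain
\[
H_L(g,g')=\int_\Gamma(g\,G_Lg'-g'G_Kg)\,dS=\int_\Gamma g'(G_Lg-G_Kg)\,dS. \tag{2.9}
\]
So $H_L$ is symmetric. By (2.7) it has the smooth real kernel $H_L(y,y')=H_L(\delta_y,\delta_{y'})$. For fixed $T'$ the functional $[\,\cdot\,,P_LT']$ on $\mathcal V$ is represented by some $f\in L^2(Y)$. Hence $H_L(\delta_y,T')=q_{K,f}(y)$ is {\it analytic} in $y\in\Gamma$.

For a unit vector $t\in\R^2$ and a complex polynomial $p$ in two variables put
\[
X_t=(it,1)\cdot\nabla_\Gamma,\qquad\langle T_{t,p},\varphi\rangle=\bigl(p(\partial_y)X_t\varphi\bigr)(0).
\]

\begin{stat}{Lemma 2.4.}
Let $L\in\mathcal A$. If $H_L(T_{t,p},T_{t,p})=0$ for all $t$ and $p$, then $L=K$.
\end{stat}

\begin{pf}
Fix $t$. Polarization in $p$ shows that all derivatives of $X_tX_t'H_L(y,y')$ vanish at $(0,0)$, where a prime indicates action on $y'$. By analyticity in $y$, all its $y'$-derivatives vanish on $\Gamma\times\{0\}$. By analyticity in $y'$, it vanishes identically.

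Fix $y\ne y'$ and consider the real $3\times3$ matrix $\Lambda=\nabla_\Gamma\otimes\nabla_\Gamma'H_L(y,y')$. We have shown that $(it,1)\cdot\Lambda(it,1)=0$ for all unit vectors $t$. Taking real and imaginary parts, we find that the symmetric part of $\Lambda$ is scalar. Thus $\Lambda\xi=a\xi+\omega\times\xi$ with $a\in\R$ and $\omega\in\R^3$. On the other hand
\[
\Lambda\nu(y')=0,\qquad\Lambda^{\mathsf T}\nu(y)=0 .
\]
Since $\det\Lambda=a(a^2+|\omega|^2)$, we get $a=0$. Then $\omega$ is parallel to both $\nu(y)$ and $\nu(y')$. These are linearly independent, because $\gamma$ is strictly concave. Hence $\Lambda=0$.

It follows that $H_L(y,y')=\alpha(y)+\alpha(y')$ with a smooth real $\alpha$. Choose a real $g\in C_0^\infty(\Gamma)$, $g\neq0$, with $\int g\,dS=\int\alpha g\,dS=0$. By (2.9), $G_Kg=G_Lg$ on $\Gamma$. Both functions have normal derivative $-g$ there. By Holmgren's theorem they agree in $\Pi\setminus K$, and hence in the unbounded component of $\R^3\setminus(K\cup L)$. They are $C^1$ up to the boundary by $W^{2,p}$ regularity. Lemma 2.2 gives $L=K$.
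\end{pf}

\subsection{Reflection of a complex plane wave}

For $\lambda\ge1$ and a unit vector $t\in\R^2$ put
\[
\zeta=\zeta(\lambda,t)=(i\lambda t,\sqrt{1+\lambda^2}),\qquad\psi_t(x)=x_3+it\cdot y .
\]
Then $\zeta\cdot\zeta=1$. On an obstacle in $\mathcal A$ the wave $e_\zeta$ is bounded, and it is exponentially small away from $0$.

\begin{stat}{Lemma 2.5.}
Fix $t$ and $N\in\mathbb N$. There are a neighbourhood $\Gamma'$ of $0$ in $\Gamma$ and functions $\mu_\lambda\to2$ in $C^\infty(\overline{\Gamma'})$ such that, as $\lambda\to\infty$ and uniformly in $L\in\mathcal A$,
\[
\|u_L[e_\zeta]-\mu_\lambda e^{\lambda\psi_t}\|_{L^2(\Gamma')}+\|u_L[e_\zeta]\|_{L^2(Y)}=O(\lambda^{-N}),\qquad\|w_L[e_\zeta]\|_{H^1}=O(\lambda).
\]
\end{stat}

\begin{pf}
Write $\psi=\psi_t$. We have $e_\zeta=e^{\lambda\psi}c_\lambda$, where
\[
c_\lambda=e^{(\sqrt{1+\lambda^2}-\lambda)x_3}\sim\sum_{j\ge0}\lambda^{-j}c^{(j)},\qquad c^{(0)}=1,
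\]
and the $c^{(j)}$ are polynomials. Also $\nabla\psi\cdot\nabla\psi=0$ and $\partial_\nu\psi(0)=1$. By the Cauchy--Kovalevskaya theorem there is an analytic function $\phi$ near $0$ with
\[
\nabla\phi\cdot\nabla\phi=0,\qquad\phi=\psi\ \text{ and }\ \partial_\nu\phi=-\partial_\nu\psi\ \text{ on }\partial K .
\]
Since $\operatorname{Re}\phi=\gamma$ on $\partial K$ and $\partial_\nu\phi(0)=-1$, we have $\operatorname{Re}\phi\le-c'|x|^2$ in $\overline{\Omega_K}$ near $0$, with $c'>0$. By the same theorem we solve near $0$, for $j=0,\dots,N$,
\begin{gather*}
2\nabla\phi\cdot\nabla a_j+(\Delta\phi)a_j=-(\Delta-1)a_{j-1},\\
a_j=c^{(j)}+\frac{\partial_\nu(c^{(j-1)}+a_{j-1})}{\partial_\nu\psi}\quad\text{on }\partial K,
\end{gather*}
where $a_{-1}=c^{(-1)}=0$. Put $z_\lambda=e^{\lambda\phi}\sum_{j=0}^N\lambda^{-j}a_j$. Near $0$ we then have $(\Delta-1)z_\lambda=O(\lambda^{-N})$ in $\Omega_K$ and $\partial_\nu(e_\zeta+z_\lambda)=O(\lambda^{-N})$ on $\partial K$.

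Let $\chi\in C_0^\infty(B_r)$ equal $1$ near $0$ and be supported where this construction is valid. Let $\chi_0\in C_0^\infty(\{x_3<0\})$ equal $1$ near $(K\cup Q)\setminus B_r$. Put $\tilde w=\chi z_\lambda-\chi_0e_\zeta$. The errors caused by the cut-offs are exponentially small. Hence $(\Delta-1)\tilde w=O(\lambda^{-N})$ in $L^2(\Omega_L)$. On $\partial L$ the function $\partial_\nu(e_\zeta+\tilde w)$ is $O(\lambda^{-N})$ and vanishes outside $\partial K\cap B_r$.

The form $E_{\Omega_L}$ is the $H^1$ scalar product, and the trace inequality on $\partial K\cap B_r$ does not depend on $L$. Therefore $\|w_L[e_\zeta]-\tilde w\|_{H^1(\Omega_L)}=O(\lambda^{-N})$ uniformly in $L$. On $Y$ we have $\chi=0$ and $e_\zeta$ is exponentially small. The assertions follow with $\mu_\lambda=c_\lambda+\sum_{j=0}^N\lambda^{-j}a_j$.
\end{pf}

Next we need the domain derivative (see Hettlich \cite{H}), with a remainder which is only polynomially large in $\lambda$.

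\begin{stat}{Lemma 2.6.}
Fix $t$. Let $\lambda$ be large and let $h$ be small, with $\lambda\|h\|_{C^1}\le1$. Write $u=u_L[e_\zeta]$ and $q=q_{L,f}$. Then, uniformly in $L\in\mathcal A$ and $\|f\|_{L^2(Y)}\le1$,
\[
\int_Yf\,(u_{L^h}[e_\zeta]-u)\,dx=\int_\Gamma h\,(\nabla_\Gamma u\cdot\nabla_\Gamma q+uq)\,dy+O(\lambda^3\|h\|_{C^1}^2).
\]
\end{stat}

\begin{pf}
Let $V=(0,0,h(y)\kappa(x_3))$, where $\kappa$ is a fixed cut-off equal to $1$ near $0$, chosen so that $\supp V\subset B_r$. For $0\le s\le1$ the map $\Phi_s=\mathrm{id}+sV$ takes $L$ onto $L^{sh}$ and is the identity on $Y$. Let $E_s$ be the pull-back of $E_{\Omega_{L^{sh}}}$ to $H^1(\Omega_L)$. The function $W_s=w_{L^{sh}}[e_\zeta]\circ\Phi_s$ satisfies
\[
E_s(W_s,\varphi)=\ell_s(\varphi):=\int_{\partial L}\varphi\,\bigl((\nabla e_\zeta)\circ\Phi_s\bigr)\cdot(\operatorname{cof}D\Phi_s)\nu\,dS .
\]
On $\partial L$ we have $x_3\le0$, and $\lambda|h|\le1$. So $e_\zeta\circ\Phi_s$ is bounded there. For $j=1,2$ it follows that
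\[
\|\partial_s^jE_s\|\le C\|h\|_{C^1}^j,\qquad\|\partial_s^j\ell_s\|\le C\lambda^{j+1}\|h\|_{C^1}^j .
\]
The constants are independent of $L$, since these derivatives involve only $B_r$. By Lemma 2.5, $\|\ell_0\|=O(\lambda)$, and hence $\|\ell_s\|=O(\lambda)$. Differentiating the equation twice, we obtain $\|\partial_s^2W_s\|_{H^1}\le C\lambda^3\|h\|_{C^1}^2$.

It remains to compute $\int_Yf\dot W\,dx$, where the dot denotes $\partial_s$ at $s=0$. For $\varphi\in H^1(\Omega_L)$ with bounded support we have $E_s(e_\zeta\circ\Phi_s+W_s,\varphi)=0$. Hence
\[
E_0(V\cdot\nabla e_\zeta+\dot W,\varphi)=-\dot E(u,\varphi).
\]
By density this holds for $\varphi=q$, and then the left-hand side is $\int_Yf\dot W\,dx$. On $\supp V$ the functions $u$ and $q$ are smooth solutions of the homogeneous Neumann problem. Therefore
\begin{align*}
\dot E(u,q)&=\int_{\Omega_L}\bigl\{(\operatorname{div}V)(\nabla u\cdot\nabla q+uq)-(DV+DV^{\mathsf T})\nabla u\cdot\nabla q\bigr\}dx\\
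&=\int_{\Omega_L}\operatorname{div}\bigl\{(\nabla u\cdot\nabla q+uq)V-(V\cdot\nabla u)\nabla q-(V\cdot\nabla q)\nabla u\bigr\}dx\\
&=-\int_\Gamma(\nabla_\Gamma u\cdot\nabla_\Gamma q+uq)\,V\cdot\nu\,dS .
\end{align*}
Since $V\cdot\nu\,dS=h\,dy$, the proof is complete.
\end{pf}

\subsection{Construction of the corrugation}

Rapidly oscillating boundary perturbations were used by Henry \cite{He} to prove generic properties of boundary value problems. Here they turn complex plane waves into prescribed point sources.

\begin{stat}{Lemma 2.7.}
Let $m\ge2$ and $T_j=T_{t_j,p_j}$, $j=1,\dots,n$. There are an integer $N$ and real functions $h_\lambda\in C_0^\infty(\R^2)$, with supports shrinking to $0$ and $\|h_\lambda\|_{C^m}\to0$, such that for each $j$
\[
\lim_{\lambda\to\infty}\ \sup_{L\in\mathcal A}\ \Bigl\|\frac{\lambda^{N-1}}{j}\,u_{L^{h_\lambda}}[e_{\zeta(j\lambda,t_j)}]-P_LT_j\Bigr\|_{L^2(Y)}=0. \tag{2.10}
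\]
\end{stat}

\begin{pf}
Let $d\ge0$ bound the degrees of the $p_j$, and put $N=m+d+7$. Choose $\rho\in C_0^\infty(\R^2)$ with $\int\rho\,dy=1$. Set
\begin{gather*}
\psi_l(y)=\gamma(y)+it_l\cdot y,\qquad\rho_{l,\lambda}(y)=p_l(-\partial_y)\bigl(\lambda\rho(\lambda^{1/2}y)\bigr),\\
h_\lambda=\lambda^{-N}\operatorname{Re}\sum_{l=1}^ne^{-l\lambda\psi_l}\rho_{l,\lambda}.
\end{gather*}
On the support of $h_\lambda$ we have $|y|=O(\lambda^{-1/2})$, so $\lambda\gamma$ is bounded. Hence $\|h_\lambda\|_{C^k}=O(\lambda^{k+1+d/2-N})$ for every $k$. In particular
\[
\|h_\lambda\|_{C^m}\to0,\qquad\lambda\|h_\lambda\|_{C^1}\to0,\qquad\lambda^{N-1}\cdot\lambda^3\|h_\lambda\|_{C^1}^2=O(\lambda^{6+d-N})\to0 .
\]

Fix $j$ and write $q=q_{L,f}$. All estimates below are uniform in $L\in\mathcal A$ and $\|f\|_{L^2(Y)}\le1$. We apply Lemmas 2.5 and 2.6 with $(j\lambda,t_j)$ in place of $(\lambda,t)$. The term $\int_Yfu\,dx$ is $O(\lambda^{-N})$. In the integral over $\Gamma$ we replace $u$ by $\mu_{j\lambda}e^{j\lambda\psi_j}$. One integration by parts and (2.7) show that the error is $O(\lambda^{-N})$. We obtain
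\[
\frac{\lambda^{N-1}}{j}\int_Yf\,u_{L^{h_\lambda}}[e_{\zeta(j\lambda,t_j)}]\,dx=\int\lambda^Nh_\lambda\,e^{j\lambda\psi_j}(2X_{t_j}q+r_\lambda)\,dy+o(1), \tag{2.11}
\]
where
\[
r_\lambda=(\mu_{j\lambda}-2)X_{t_j}q+(j\lambda)^{-1}(\nabla_\Gamma\mu_{j\lambda}\cdot\nabla_\Gamma q+\mu_{j\lambda}q)
\]
tends to $0$ with all its derivatives near $y=0$.

Write the real part in $h_\lambda$ as half the sum of $n$ terms and their conjugates. The unconjugated term with $l=j$ contributes to (2.11) the quantity
\[
\int\lambda\rho(\lambda^{1/2}y)\,p_j(\partial_y)\bigl(X_{t_j}q+\tfrac12r_\lambda\bigr)\,dy=\langle T_j,q\rangle+o(1).
\]
Each of the other terms has the form $\int e^{i\lambda\xi\cdot y}\beta_\lambda(y)\,dy$, where $\xi=jt_j\mp lt_l$ satisfies $|\xi|\ge1$. The amplitude $\beta_\lambda$ is the product of $e^{(j-l)\lambda\gamma}$, of $\rho_{l,\lambda}$ or its conjugate, and of a function bounded in $C^\infty$. Its derivatives of order $k$ are thus $O(\lambda^{1+d/2+k/2})$. Repeated integration by parts shows that these terms tend to $0$.

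Since $\langle T_j,q\rangle=\int_Yf\,P_LT_j\,dx$, taking the supremum over $f$ gives (2.10).
\end{pf}

\subsection{Proof of Proposition 2.1}

Since $K$ is an interior point of $\mathcal B$, there is $m\ge2$ such that $K^h\in\mathcal B$ for all small $h$ with $\|h\|_{C^m}$ sufficiently small. Enumerate as $T_1,T_2,\dots$ the distributions $T_{t,p}$ for which $t$ lies in a countable dense subset of the unit circle and $p$ has coefficients in $\mathbb Q+i\mathbb Q$.

Fix $n$ and take $h_\lambda$ from Lemma 2.7. For large $\lambda$ there is $K'_\lambda\in\mathcal C$ such that the pair $K^{h_\lambda},K'_\lambda$ satisfies (2.4) and $d_H(K^{h_\lambda},K'_\lambda)\ge\sigma$. By Lemma 2.3, $K'_\lambda=(L_\lambda)^{h_\lambda}$ with $L_\lambda\in\mathcal A$. From (2.4) and (2.6) we get
\[
\bigl[u_{K^{h_\lambda}}[e_{\zeta(j\lambda,t_j)}],\,u_{K'_\lambda}[e_{\zeta(j\lambda,t_j)}]\bigr]=0,\qquad j=1,\dots,n. \tag{2.12}
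\]
By (C1), along a sequence $\lambda\to\infty$ the obstacles $K'_\lambda$ converge to some $L^{(n)}\in\mathcal C$. Since $h_\lambda\to0$ in $C^1$, also $L_\lambda\to L^{(n)}$. Thus $L^{(n)}\in\mathcal A$ and $d_H(K,L^{(n)})\ge\sigma$.

Multiply both fields in (2.12) by $\lambda^{N-1}/j$. By (2.10) and (2.8) they converge weakly in $\mathcal V$ to $P_KT_j$ and $P_{L^{(n)}}T_j$. Hence (2.5) gives
\[
H_{L^{(n)}}(T_j,T_j)=0,\qquad j=1,\dots,n .
\]

Now let $n\to\infty$ and use (C1), (2.8) and (2.5) once more. We obtain $L\in\mathcal A$ with $d_H(K,L)\ge\sigma$ and $H_L(T_j,T_j)=0$ for all $j$. Since the kernel of $H_L$ is smooth, $H_L(T_{t,p},T_{t,p})=0$ for all $t$ and $p$. Lemma 2.4 gives $L=K$, a contradiction. This proves Proposition 2.1 and Theorem 1.1. \hfill$\Box$

\section{Proof of Theorem 1.2}

Let $K$ satisfy (1.1) and let $K'$ have the same data. A common translation multiplies both amplitudes by the same factor, so we may assume that $B=\overline{B_R}$. By Lemma 2.1 we also have $K'\subset B$. In this section $\tau$ is variable, and we put
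\[
\tau_*=\frac{16}{9R}.
\]

\subsection{Two operator inequalities}

For an obstacle $L$ let $F_L(\tau)$ be the integral operator on $L^2(S^2)$ with kernel
\[
F_L(\tau;\theta,\omega)=\frac{\tau}{2\pi}A_L(i\tau,\theta,-\omega).
\]
The data determine the diagonal of this kernel. Put $(Jf)(\theta)=f(-\theta)$ and $W_L(\tau)=J-F_L(\tau)$. For $\tau=-ik$ with $k>0$, (S2) says that $W_L(\tau)J$ is unitary and that $W_L(-\tau)=W_L(\tau)^*$. By meromorphic continuation,
\[
F_L(-\tau)=J-W_L(\tau)^{-1}. \tag{3.1}
\]

Now let $\tau>0$ and $v_f=\int_{S^2}e_{\tau\theta}f(\theta)\,d\theta$. By (2.2) and (2.3), $F_L(\tau)$ is a real, compact, nonnegative operator, and for real $f$
\[
(F_L(\tau)f,f)=\frac{\tau}{8\pi^2}\,b_L(v_f,v_f).
\]

\begin{stat}{Lemma 3.1.}
If $L\subset B$, then for real $f$
\[
\frac{\tau^3}{8\pi^2}\int_Lv_f^2\,dx\le(F_L(\tau)f,f)\le(F_B(\tau)f,f). \tag{3.2}
\]
\end{stat}

\begin{pf}
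The first inequality is immediate from (2.2). Write $v=v_f$. By (2.1) and (2.2), $b_L(v,v)$ is the maximum over real $\varphi\in H^1(\R^3)$ of
\[
E_L(v,v)+2\int_{\partial L}\partial_\nu v\,\varphi\,dS-E_{\Omega_L}(\varphi,\varphi).
\]
With $D=B_{R+1}$, Green's formula turns this expression into
\[
E_D(v,v)+2\int_{\partial D}\partial_\nu v\,\varphi\,dS-E_{\R^3\setminus D}(\varphi,\varphi)-E_{D\setminus L}(v+\varphi,v+\varphi),
\]
which increases with $L$.
\end{pf}

Introduce the compact self-adjoint operator
\[
M_L(\tau)=F_L(\tau)^{1/2}JF_L(\tau)^{1/2},
\]
and let $\mu_L(\tau)$ be the maximum of its spectrum. This is a continuous function of $\tau>0$. The map $f\mapsto F_L^{1/2}f$ is an isomorphism of $\ker W_L$ onto $\ker(M_L-I)$, with inverse $JF_L^{1/2}$.

We shall use Douglas's lemma \cite{D}: if bounded operators $S_1,S_2$ satisfy $S_1S_1^*\le S_2S_2^*$, then $S_1=S_2C$ with $\|C\|\le1$.

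\subsection{An estimate of the second eigenvalue from above}

\begin{stat}{Lemma 3.2.}
Let $L\subset B$. Then $\dim\ker W_L(\tau)\le1$ for $0<\tau\le\tau_*$, and $\mu_L(\tau)<1$ for $0<\tau<1/R$.
\end{stat}

\begin{pf}
We use the modified spherical Bessel functions
\[
i_l(s)=\sum_{m\ge0}\frac{s^{l+2m}}{2^m\,m!\,(2l+2m+1)!!},\qquad k_l(s)=\frac{e^{-s}}{s}\sum_{m=0}^l\frac{(l+m)!}{m!\,(l-m)!\,(2s)^m}.
\]
If $f$ is a spherical harmonic of degree $l$, then $v_f(x)=4\pi i_l(\tau|x|)f(x/|x|)$. Separation of variables gives
\[
F_B(\tau)f=\beta_lf,\qquad M_B(\tau)f=(-1)^l\beta_lf,\qquad\beta_l=\frac{2i_l'(s)}{-k_l'(s)}>0,\quad s=\tau R .
\]
Termwise comparison shows that $-k_l'$ increases with $l$. For $l\ge2$ and $s\le2$, the ratio of corresponding terms of $i_{l+2}'$ and $i_l'$ is at most $2s^2/63<1$. Hence $\beta_l\le\beta_2$ for even $l\ge2$. Furthermore
\[
(2i_0+k_0)'=\frac{e^s}{s^2}(s-1),\qquad(2i_2+k_2)'=\frac{e^s}{s^4}(s^3-4s^2+9s-9).
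\]
The cubic is increasing and equals $-17/729$ at $s=16/9$. Therefore $\beta_0<1$ for $s<1$, and $\beta_2<1$ for $s\le16/9$.

By (3.2), $F_L^{1/2}=F_B^{1/2}C$ with $\|C\|\le1$. Thus $M_L=C^*M_BC$, and $\mu_L\le\max(\beta_0,\beta_2)$. This gives the second assertion. The functions $\varphi$ for which $C\varphi$ has mean zero form a subspace of codimension at most one. On it we have $(M_L\varphi,\varphi)\le\beta_2\|\varphi\|^2$. This gives the first assertion.
\end{pf}

\subsection{An estimate of the first eigenvalue from below}

\begin{stat}{Lemma 3.3.}
There is $\tau_0\in(0,\tau_*)$ such that $\ker W_K(\tau_0)\ne\{0\}$.
\end{stat}

\begin{pf}
Define $P:L^2(S^2)\to L^2(K)$ by $Pf=(\tau^3/8\pi^2)^{1/2}v_f$. By (3.2), $P^*=F_K^{1/2}C$ with $\|C\|\le1$. Thus $PJP^*=C^*M_KC$. The kernel of $PJP^*$ is
\[
\frac{\tau^3}{8\pi^2}\int_{S^2}e^{\tau\theta\cdot(x-x')}d\theta=\frac{\tau^3}{2\pi}\,\frac{\sinh\tau|x-x'|}{\tau|x-x'|}\ge\frac{\tau^3}{2\pi}\Bigl(1+\frac{\tau^2|x-x'|^2}{6}\Bigr).
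\]
Write $|K|=4\pi a^3/3$. Among sets of given volume the ball has the least second moment. So, with $\bar x$ the centroid of $K$,
\[
\int_K\int_K|x-x'|^2dx\,dx'=2|K|\int_K|x-\bar x|^2dx\ge\frac65a^2|K|^2 .
\]
Testing $PJP^*$ on a constant function, we obtain
\[
\mu_K(\tau)\ge\frac23(\tau a)^3\Bigl(1+\frac{(\tau a)^2}{5}\Bigr).
\]
By (1.1), $(\tau_*a)^3\ge\frac29(\frac{16}9)^3>1.24$, and hence $(\tau_*a)^2>1.15$. Therefore
\[
\mu_K(\tau_*)>\tfrac23\cdot1.24\cdot1.23>1 .
\]
By Lemma 3.2 and continuity, $\mu_K(\tau_0)=1$ for some $\tau_0\in(0,\tau_*)$. Since $M_K(\tau_0)$ is compact, $1$ is an eigenvalue.
\end{pf}

\subsection{Recovery of the resonant state}

Let $L$ be $K$ or $K'$. The operator $W_L(\tau_0)$ is self-adjoint and Fredholm. By Lemma 3.2 there are two cases.

If $\ker W_L(\tau_0)=\{0\}$, then (3.1) shows that $F_L(-\tau)$ is holomorphic at $\tau_0$.

Otherwise the kernel is spanned by one real function $f_L$. This function is real analytic, since $f_L=JF_L(\tau_0)f_L$. Now $W_L(\tau)^{-1}$ has a pole at $\tau_0$, of some order $n_L\ge1$. Its leading Laurent coefficient $Z\neq0$ satisfies $W_L(\tau_0)Z=ZW_L(\tau_0)=0$. Hence $Z$ is a multiple of $f_L\otimes f_L$. By (3.1) and (S1),
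\[
\lim_{\tau\to\tau_0}(\tau-\tau_0)^{n_L}F_L(-\tau;\theta,\theta)=c_Lf_L(\theta)^2,\qquad c_L\ne0. \tag{3.3}
\]

By Lemma 3.3 the second case occurs for $K$. By Lemma 2.1 the function $F_L(-\tau;\theta,\theta)$ is the same for both obstacles. So (3.3) shows that the second case also occurs for $K'$, that $n_K=n_{K'}$, and that $c_Kf_K^2=c_{K'}f_{K'}^2$. The ring of analytic functions on $S^2$ has no zero divisors. Therefore $f_K$ and $f_{K'}$ are proportional, and $f=f_K$ satisfies
\[
F_K(\tau_0)f=Jf=F_{K'}(\tau_0)f .
\]
This means that at $\tau=\tau_0$ the scattered waves $w_K[v_f]$ and $w_{K'}[v_f]$ have the same far field. Outside $B$ each spherical harmonic component of their difference is a multiple of $k_l(\tau_0|x|)$, and all these multiples vanish. By analyticity, $u_K[v_f]=u_{K'}[v_f]$ in the unbounded component of $\R^3\setminus(K\cup K')$.

These total fields are not identically zero. Otherwise $v_f$ would belong to $H^1(\R^3)$, which forces $v_f=0$ and then $f=0$. Lemma 2.2 with $\Pi=\emptyset$ gives $K=K'$. \hfill$\Box$

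\section{Remarks and open problems}

\subsection{Remarks on the proofs}

The proof of Theorem 1.1 uses only (2.4). Thus a generic obstacle is determined by its convex hull together with its back-scattering amplitude at the single wave number $k=i$.

The proof of Theorem 1.2 gives a criterion which can be checked on the data. Suppose that the convex hull lies in a ball of radius $R$. If the continued back-scattering amplitude has a pole at $k=-i\tau_0$ with $0<\tau_0\le16/(9R)$, then the obstacle is identifiable. The number $16/9$ is nearly the best possible in Lemma 3.2, since for the ball $\ker W_B(\tau)$ has dimension five at $\tau R=1.783\ldots$.

\subsection{Some open problems}

\noindent$\bullet$ We have not proved that {\it every} sound-hard obstacle is identifiable. If two different obstacles have the same data, then both lie in the meagre exceptional set of Theorem 1.1 and both violate (1.1). At a multiple pole the right-hand side of (3.3) becomes a sum of squares, and such a sum need not determine its terms.

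\medskip
\noindent$\bullet$ Both proofs use analytic continuation of the data and give no stability estimate. It would be interesting to know what remains true when the echoes are recorded only for a finite time.

\medskip
\noindent$\bullet$ Does the construction of Subsection 2.6 extend to perfect conductors for the Maxwell system and to cavities in an elastic body?

\begin{thebibliography}{99}

\bibitem{C} T. J. Christiansen, Inverse obstacle problems with backscattering or generalized backscattering data in one or two directions, Asymptot. Anal. {\bf 81} (2013).

\bibitem{CK} D. Colton and R. Kress, {\it Inverse Acoustic and Electromagnetic Scattering Theory}, 4th ed., Springer, 2019.

\bibitem{D} R. G. Douglas, On majorization, factorization, and range inclusion of operators on Hilbert space, Proc. Amer. Math. Soc. {\bf 17} (1966), 413--415.

\bibitem{He} D. Henry, {\it Perturbation of the Boundary in Boundary-Value Problems of Partial Differential Equations}, Cambridge University Press, 2005.

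\bibitem{H} F. Hettlich, Fr\'echet derivatives in inverse obstacle scattering, Inverse Problems {\bf 11} (1995), 371--382.

\bibitem{I} M. Ikehata, The enclosure method for inverse obstacle scattering problems with dynamical data over a finite time interval II. Obstacles with a dissipative boundary or finite refractive index and back-scattering data, Inverse Problems {\bf 28} (2012), 045010.

\bibitem{KR} R. Kress and W. Rundell, Inverse obstacle scattering using reduced data, SIAM J. Appl. Math. {\bf 59} (1998), 442--454.

\bibitem{La} C. Labreuche, Uniqueness and stability of the recovery of a sound soft obstacle from a knowledge of its scattering resonances, Comm. Partial Differential Equations {\bf 23} (1998).

\bibitem{LP1} P. D. Lax and R. S. Phillips, {\it Scattering Theory}, revised ed., Academic Press, 1989.

\bibitem{LP2} P. D. Lax and R. S. Phillips, Decaying modes for the wave equation in the exterior of an obstacle, Comm. Pure Appl. Math. {\bf 22} (1969), 737--787.

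\bibitem{LP3} P. D. Lax and R. S. Phillips, The scattering of sound waves by an obstacle, Comm. Pure Appl. Math. {\bf 30} (1977), 195--233.

\bibitem{LL} J. Li and X. Liu, Inverse obstacle scattering from multi-frequency near-field backscattering data, arXiv:2604.09642.

\bibitem{LLS} J. Li, X. Liu and Q. Shi, Identifying convex obstacles from backscattering far field data, arXiv:2505.11850.

\bibitem{Li} X. Liu, The interior inverse scattering problem from backscattering data: spectral comparison and uniqueness results, arXiv:2610.08011.

\bibitem{M} A. Majda, A representation formula for the scattering operator and the inverse problem for arbitrary bodies, Comm. Pure Appl. Math. {\bf 30} (1977), 165--194.

\bibitem{Mo} C. B. Morrey, {\it Multiple Integrals in the Calculus of Variations}, Springer, 1966.

\bibitem{PS} V. Petkov and L. Stoyanov, Sojourn times, singularities of the scattering kernel and inverse problems, in {\it Inside Out}, MSRI Publications {\bf 47}, 2003.

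\bibitem{S} P. Stefanov, Generic uniqueness for two inverse problems in potential scattering, Comm. Partial Differential Equations {\bf 17} (1992), 55--68.

\bibitem{Z} M. Zworski, Singular part of the scattering matrix determines the obstacle, Osaka J. Math. {\bf 38} (2001), 13--20.

\end{thebibliography}

\end{document}
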